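# The computational limit of nonlinear sufficient dimension reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much of a regression on a $p$-dimensional Gaussian predictor can be extracted efficiently from $p^\kappa$ observations, with no assumption on the form of the regression. Along a subsequence, every such problem has a limit, called its profile, in which the response depends on independent normal variables graded by polynomial degree. From the profile we construct an increasing family of $\sigma$-fields indexed by $\kappa$. A polynomial-time procedure, given no information about the model, is proved to be unbiased and exhaustive for the $\sigma$-field at $\kappa$ when $n\ge p^{\kappa+\varepsilon}$. Conversely, every profile is realized by regressions in which no low-degree predictor improves on that $\sigma$-field when $n\le p^{\kappa-\varepsilon}$. This identifies the whole learning curve and extends the generative leap exponent from linear to arbitrary polynomial sufficient predictors. It also shows that a predictor which cannot be estimated consistently may lower the sample size needed for another, producing critical exponents such as $11/5$.

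## 1. Introduction

Let $\mathbf X$ be a predictor in $\mathbb R^p$ and $Y$ a response. Linear sufficient dimension reduction (SDR) [Li (1991), Cook and Weisberg (1991)] looks for a matrix $\boldsymbol\eta$ with few columns such that

$$Y\perp\!\!\!\perp \mathbf X\mid \boldsymbol\eta^\top\mathbf X. \tag{1}$$

Nonlinear SDR [Cook (2007)] asks instead for a low-dimensional function $\boldsymbol\phi$ such that

$$Y\perp\!\!\!\perp \mathbf X\mid \boldsymbol\phi(\mathbf X). \tag{2}$$

Li, Artemiou and Li (2011) treated both problems by principal support vector machines, and proved that the population kernel solution is a function of $\boldsymbol\phi(\mathbf X)$. Lee, Li and Chiaromonte (2013) took the smallest sufficient $\sigma$-field as the target. For recent convergence rates, see Choi, Tang and Li (2026).

These results do not say whether the reduction can be found when $p$ is large, which is when it is needed. Kernels alone are not enough. With $p^\kappa$ observations on a sphere and nonintegral $\kappa$, kernel ridge regression recovers only the polynomial part of degree $\lfloor\kappa\rfloor$ [Ghorbani et al. (2021)].

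For model (1) with Gaussian $\mathbf X$, the question has an answer. Damian et al. (2024) and Damian, Lee and Bruna (2025) showed that the sample size required by efficient methods has exponent $\max(1,L/2)$, where the *generative leap* $L$ is read off the conditional inverse moments. Their lower bounds are for low-degree tests.

For model (2), the results known to us concern particular constructions. Nichani, Damian and Lee (2023), Wang, Nichani and Lee (2023) and Fu et al. (2024) learn functions of polynomial predictors under structural conditions on the predictors and nondegeneracy conditions on the link. Dandi et al. (2025) conjecture a general principle for hierarchical targets. Tabanelli et al. (2026) study spectral methods for a growing number of random polynomial predictors.

In this paper we give an answer for arbitrary regressions on a Gaussian predictor. We attach to the regression a nonincreasing function $R(\kappa)$ and prove two statements.

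- With $p^{\kappa+\varepsilon}$ observations, a polynomial-time procedure that knows nothing about the model achieves prediction risk $R(\kappa)+o(1)$.
- With $p^{\kappa-\varepsilon}$ observations, low-degree predictors cannot achieve less, in the worst case over regressions with the same profile.

The result goes beyond earlier work in three ways. First, it places no condition on the link or on the nonlinear predictors, and it does not even assume (2). Second, it gives the risk at each sample exponent, and not only the exponent of complete recovery. The lower bound is proved directly for prediction, because some components can be detected long before they can be estimated. Third, the answer is not obtained by applying the linear theory to polynomial features. Inconsistent estimates have to be retained and reused.

Several ingredients come from elsewhere. Limits of Gaussian polynomials were described by Herry, Malicet and Poly (2024), Assaad (2026) and Jones (2026), following De and Servedio (2014); we use the formulation of Jones. Conditioning on previously recovered directions appears in Chen and Meka (2020) and Damian, Lee and Bruna (2025). Tensor unfolding is due to Montanari and Richard (2014), and tree-indexed statistics are familiar from approximate message passing [Montanari and Wein (2022)]. Our lower bound adapts the cumulant method of Schramm and Wein (2022).

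Section 2 explains the idea through two examples. Section 3 defines the population target, and Section 4 gives the estimation procedure. The two main theorems are in Section 5. Section 6 contains consequences and limitations. All proofs are in the Appendix.

## 2. Graded inverse regression: The basic idea

Throughout, $\mathbf X\sim N(\mathbf 0,\mathbf I_p)$ and $Y\in[0,1]$. A one-to-one transformation puts any real or categorical response in this range.

First, let $Y$ depend on

$$\phi(\mathbf X)=(\mathbf v^\top\mathbf X)^2+(\mathbf X^\top\mathbf A\mathbf X-\operatorname{tr}\mathbf A),$$

where $\|\mathbf v\|=1$, $2\operatorname{tr}\mathbf A^2=1$, and the symmetric matrix $\mathbf A$ has operator norm tending to zero. Then $\phi$ converges in law to $Z_1^2+Z_2$, with $Z_1,Z_2$ independent standard normal. Thus the nonlinear problem becomes a linear one in $(Z_1,Z_2)$. But $Z_1$ has about $p$ unknown coefficients and $Z_2$ has about $p^2$. We record this by giving them *grades* 1 and 2.

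An inverse moment of degree $w$ has about $p^w$ coordinates. Its sample version from $n=p^\kappa$ observations therefore has squared error about $p^{w-\kappa}$. If $\kappa<w$ it is inconsistent, but it is still unbiased and can be inserted in another inverse moment computed from fresh data. Inserting independent estimates with squared norms $p^{e_1},\dots,p^{e_m}$ gives a new estimate with squared norm about $p^e$, where

$$e=(w-\kappa+e_1+\cdots+e_m)^+. \tag{3}$$

For the second example, let $Z_1$ have grade 1, let $Z_2$ have grade 3, and let $Y$ be binary with

$$P(Y=1\mid Z)=\tfrac12+b_1(Z_2)+b_1(Z_1)\,b_2(Z_2)+b_5(Z_1). \tag{4}$$

Here $b_m$ is a bounded function, small enough for (4) to be a probability, whose first nonzero Hermite coefficient has order $m$.

If $Z_2$ were unobservable noise, recovering $Z_1$ would require $\kappa>5/2$. For $\kappa<3$ we cannot estimate $Z_2$ consistently, but (3) gives it exponent $3-\kappa$. The interaction term then gives $Z_1$ exponent $(7-3\kappa)^+$, and the last term allows the iteration $e\mapsto(1-\kappa+4e)^+$. This iteration reaches zero precisely when $\kappa>11/5$. We shall see that $11/5$ is the threshold.

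## 3. The attainable reduction at the population level

### 3.1. Profiles

Let $\mathcal C_w$ be the $w$th Wiener chaos of $\mathbf X$, that is, the span of the Hermite polynomials of total degree $w$. Its dimension is at most $p^w$. Let $\Pi_w$ be the orthogonal projection onto it.

For $u\in\mathcal C_w$ and $v\in\mathcal C_{w'}$, the Wick product is $u\diamond v=\Pi_{w+w'}(uv)$. We write $\partial_u$ for the adjoint of $v\mapsto u\diamond v$. The map $u_1\otimes\cdots\otimes u_m\mapsto u_1\diamond\cdots\diamond u_m$ has norm at most $\sqrt{D!}$ on the Hilbert tensor product, where $D$ is the total degree. See Janson (1997) for the standard facts on Gaussian spaces that we use.

A *graded model* is a joint distribution of $Y$ and a finite or countable family $Z=(Z_a)$ of independent standard normal variables, each with a grade $w_a\in\{1,2,\dots\}$. Let $\mathcal D_w$ be the closed span of the $Z_a$ of grade $w$. Its elements are called *directions*.

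The Hermite product $H_\alpha(Z)$ has graded degree $\sum_a\alpha_aw_a$. Let $\mathcal H_D$ be the closed span of the products of graded degree $D$. In a graded model, $\Pi_D$ denotes projection onto $\mathcal H_D$, and $H_\alpha\diamond H_{\alpha'}=H_{\alpha+\alpha'}$.

**Definition 1.** A graded model $(Y,Z)$ is a *profile* of a sequence of regressions $(\mathbf X^{(p)},Y^{(p)})$ if there are unit vectors $Z_a^{(p)}\in\mathcal C_{w_a}$ such that:

1. $(Y^{(p)},Z^{(p)})\to(Y,Z)$ in finite-dimensional distributions;
2. $\|\Pi_Df(Y^{(p)})\|\to\|\Pi_Df(Y)\|$ for every $D$ and every continuous $f$.

The second condition says that $Z$ omits no information of bounded degree.

**Proposition 1.** *Every sequence of regressions has a subsequence with a profile.*

*Suppose, in addition, that $Y\mid\mathbf X\sim Q(\cdot\mid\boldsymbol\phi^{(p)}(\mathbf X))$, where $Q$ is a fixed weakly continuous kernel and $\boldsymbol\phi^{(p)}$ consists of a fixed number of polynomials of degree at most $k$ with bounded second moments. Then the profile can be chosen with all grades at most $k$, and along the subsequence*

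$$E\operatorname{var}[f(Y^{(p)})\mid\mathbf X]\to E\operatorname{var}[f(Y)\mid Z]$$

*for every continuous $f$.*

### 3.2. The attainable $\sigma$-field

We now turn rule (3) into a definition.

**Definition 2.** Let $U_w(e)$, $e\ge0$, be closed subspaces of $\mathcal D_w$ that increase with $e$, and put $V=\bigoplus_wU_w(0)$. The family is *$\kappa$-stable* if the following hold.

**(S1)** $U_w(e)=\mathcal D_w$ whenever $e\ge w/2$.

**(S2)** Let $m\ge0$, let $u_i\in U_{w_i}(e_i)$, and let $T$ be bounded and $\sigma(Y,V)$-measurable. Then, for every $w$, the direction $v\in\mathcal D_w$ determined by

$$E(vu)=E[T\cdot(u_1\diamond\cdots\diamond u_m\diamond u)]\quad\text{for all }u\in\mathcal D_w \tag{5}$$

belongs to $U_w\big((w-\kappa+e_1+\cdots+e_m)^+\big)$.

Condition (S1) reflects unfolding, which handles an entirely unknown factor of grade $w$ at a price of $p^{w/2}$. By continuity, (S2) extends to square-integrable $T$.

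The family with $U_w(e)=\mathcal D_w$ for all $e$ is stable, and intersections of stable families are stable. Hence there is a smallest one. Denote its space $V$ by $V_\kappa$. We call $\sigma(V_\kappa)$ the *attainable $\sigma$-field* and put

$$R_f(\kappa)=E\operatorname{var}[f(Y)\mid V_\kappa].$$

**Proposition 2.** *The space $V_\kappa$ increases with $\kappa$ and contains no nonzero direction of grade above $\kappa$. For $D\le\kappa$, the variable $\Pi_Df(Y)$ is $\sigma(V_\kappa)$-measurable. Consequently,*

$$R_f(\kappa)\le\Big\|f(Y)-\sum_{D\le\kappa}\Pi_Df(Y)\Big\|^2,\qquad \lim_{\kappa\to\infty}R_f(\kappa)=E\operatorname{var}[f(Y)\mid Z].$$

A grade-preserving orthogonal change of coordinates takes a profile to a profile: any infinite sums can be truncated slowly as $p$ grows. We therefore assume that $V_\kappa$ is spanned by a subset of the $Z_a$.

## 4. Estimation procedure

Fix a rational $\kappa\ge1$, a number $\varepsilon>0$ and an integer $r>\kappa/\varepsilon$. The data are split into batches of size $n_0=\lceil p^{\kappa+\varepsilon/2}\rceil$, each used once. For a bounded function $T(\mathbf X,Y)$, called a *test*, the sample version of $\Pi_DT$ is $\sum_hE_{n_0}(Th)h$. Here $h$ runs over an orthonormal basis of $\mathcal C_D$, and $E_{n_0}$ is the mean over a batch.

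Suppose we are given a set of tests and an operator $J$ of norm at most 1 on each chaos. A *tree* $\tau$ consists of a degree $D\ge1$, a test $T$, and $m\ge0$ subtrees $\tau_i$ of degrees $w_i$. Define its value, budget and cost recursively by

$$u(\tau)=\partial_{Ju(\tau_1)}\cdots\partial_{Ju(\tau_m)}\Pi_{D+w_1+\cdots+w_m}T\in\mathcal C_D,$$

$$\beta(\tau)=\kappa-\sum_ie(\tau_i),\qquad e(\tau)=D-\beta(\tau).$$

The tree is *admissible* if $\beta(\tau)>D/2$ and every $\tau_i$ is admissible with $e(\tau_i)>0$. The estimate $\hat u(\tau)$ uses the sample version of each projection, with a new batch at every node.

For an integer $j$ satisfying

$$1\le j\le\min\{D,\beta(\tau)\}, \tag{6}$$

define $M_{\tau,j}:\mathcal C_{D-j}\to\mathcal C_j$ by $M_{\tau,j}q=\partial_qu(\tau)$.

Start with an empty list of predictors. At stage $s=1,\dots,s_p$, with current list $\psi_1,\dots,\psi_d$, carry out steps 1–4.

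1. Take as tests the sines and cosines of $\theta_0Y+\sum_l\theta_l\psi_l(\mathbf X)$, where every $\theta_l$ is a multiple of $1/s!$ in $[-s,s]$.
2. Put $J=J_s=(I+sN_s)^{-1}$, where $N_su=\sum_l\psi_l\diamond\partial_{\psi_l}u$. This operator suppresses terms involving predictors already found.
3. For each admissible tree with at most $s$ nodes and each $j$ in (6), compute $2r$ independent estimates of $M_{\tau,j}$ and form $\hat M_1\hat M_2^*\cdots\hat M_{2r-1}\hat M_{2r}^*$. Sum over trees and symmetrize. The result, $\hat G_j$, estimates
$$G_j=\sum_\tau(M_{\tau,j}M_{\tau,j}^*)^r.$$
4. Append to the list the orthonormal eigenvectors of each $\hat G_j$ whose eigenvalues exceed $1/s$.

After the last stage, prediction is done as follows.

5. On a new batch, regress $f(Y)$ by least squares on the last set of tests with $\theta_0=0$, with coefficients restricted to $[-s_p,s_p]$. Truncate the fit to the range of $f$, and call it $\hat F$.

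Since $\kappa$ is rational, positive costs are bounded away from zero. The number of subtrees at a node, and hence every chaos order that occurs, is therefore bounded in terms of $\kappa$.

Given a bound on the length of the list, the Hilbert–Schmidt norm $\|G_j\|_{\rm HS}$ is at most a computable constant $c_s$, independent of $p$ and of the regression. In step 4 we keep at most $s^2(c_s+1)^2$ eigenvectors for each $j$. This cap has no effect when $\|\hat G_j-G_j\|_{\rm HS}\le1$.

Thus the numbers of tests, trees and batches through stage $s$ are bounded by a computable constant $C_s\ge s$. We take $C_s$ increasing and large enough to dominate the constants in Appendix A.3. Let $s_p$ be the largest $s$ with $C_s\le\log p$. Then $s_p\to\infty$, the procedure uses at most $p^{\kappa+\varepsilon}$ observations for large $p$, and the number of arithmetic operations is polynomial in $p$.

## 5. Asymptotic analysis

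### 5.1. Unbiasedness and exhaustiveness

In the following theorem, distances are in $L_2(P_{\mathbf X})$, and $(\mathbf X_0,Y_0)$ is a new observation.

**Theorem 1.** *Let a sequence of regressions have profile $(Y,Z)$, and apply the procedure of Section 4.*

1. *(Unbiasedness.) Fix $s$ and let $a_p\to\infty$. The largest distance from a predictor retained in the first $s$ stages to the polynomials of degree at most $\kappa$ in $\{Z_a^{(p)}:Z_a\in V_\kappa,\ a\le a_p\}$ tends to zero in probability.*
2. *(Exhaustiveness.) If $Z_a\in V_\kappa$, the distance from $Z_a^{(p)}$ to the span of all retained predictors tends to zero in probability.*
3. *(Risk.) For every continuous $f$,*
$$\limsup_{p\to\infty}E[f(Y_0)-\hat F(\mathbf X_0)]^2\le R_f(\kappa).$$

For irrational $\kappa$, the same risk bound follows by running the procedure at a slightly larger rational value.

### 5.2. The lower bound

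Say that a predictor has *order* at most $t$ if it is a sum of square-integrable functions, each depending on $\mathbf X_0$ and on at most $t$ training pairs. This is the low coordinate degree class of Kunisky (2024), with observations as coordinates. It contains all U-statistics of order $t$, and all polynomials of degree $t$ in arbitrary bounded transformations of the observations.

**Theorem 2.** *Let $(Y,Z)$ be any graded model, and let $\kappa,\varepsilon>0$. There are $\delta>0$ and priors $\pi_p$ on regressions with $\mathbf X\sim N(\mathbf 0,\mathbf I_p)$ having the following properties.*

1. *There are sets $\mathcal P_p$ with $\pi_p(\mathcal P_p)\to1$ such that every sequence chosen from them has profile $(Y,Z)$.*
2. *If $n\le p^{\kappa-\varepsilon}$ and $f$ is continuous, then every predictor $\hat F$ of order at most $p^\delta$ has prior-averaged risk*
$$E[f(Y_0)-\hat F]^2\ge R_f(\kappa)-o(1).$$
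*This remains true if the predictor is told the functions of $\mathbf X$ that realize $V_\kappa$.*

*If $Y$ depends on $Z$ through finitely many graded polynomials of degree at most $k$, the priors are supported on models (2) with a fixed number of polynomial predictors of degree at most $\max(k,2)$.*

The function $R_f$ is monotone, so it has at most countably many discontinuities. At any other $\kappa$, the two theorems show that with $n=p^\kappa$ the risk $R_f(\kappa)$ can be approached as closely as desired in polynomial time, and cannot be improved by predictors of order $p^{o(1)}$.

## 6. Applications and further discussion

When $\kappa$ is at least as large as every grade, the attainable space has a simpler description. For a closed graded subspace $V$, let $L(V)$ be the smallest total grade of directions $q_1,\dots,q_l\perp V$, with $l\ge1$, such that

$$E(q_1\diamond\cdots\diamond q_l\mid Y,V)\ne0.$$

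Put $L(V)=\infty$ if there are no such directions.

**Corollary 1.** *If all grades are at most $k$ and $\kappa\ge k$, then $V_\kappa$ is the smallest closed graded subspace $V$ with $L(V)\ge2\kappa$.*

*Suppose also that $Z$ is finite, its largest grade is $k$, and no proper graded subspace is sufficient for $Y$. Let $L$ be the maximum of $L(V)$ over proper graded subspaces. Then $L<\infty$, and $V_\kappa$ is sufficient if and only if $\kappa\ge k$ and $\kappa>L/2$.*

The critical exponent for complete recovery is thus

$$\max(k,\,L/2).$$

For $k=1$ this is the exponent of Damian, Lee and Bruna (2025). For one predictor of grade $k$ and a link of generative exponent $m$, it is $\max(k,km/2)$. In particular, if $m\le2$, the exponent is that of the number of coefficients of the predictor, however nonlinear the link.

Below the largest grade, the full Definition 2 is needed.

**Corollary 2.** *In model (4), $V_\kappa=\{0\}$ for $\kappa\le11/5$; $V_\kappa=\operatorname{span}(Z_1)$ for $11/5<\kappa<3$; and $V_\kappa=\operatorname{span}(Z_1,Z_2)$ for $\kappa\ge3$. For $f(y)=y$, the risk drops by $Eb_5(Z_1)^2$ at $11/5$.*

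The procedure recovers the graded constituents of a sufficient predictor, which may generate a finer $\sigma$-field than the predictor itself. In the first example of Section 2, these constituents are $Z_1$ and $Z_2$. In the polynomial setting of Proposition 1, once $V_\kappa$ is sufficient, step 5 consistently estimates each $E[f(Y)\mid\mathbf X]$. These functions generate the smallest sufficient $\sigma$-field.

The results have the following limits.

- The design is Gaussian with known mean and covariance.
- Theorem 1 is asymptotic and its constants are large. We do not propose the procedure as a practical algorithm.
- Theorem 2 is an unconditional bound for a restricted class. It is the usual low-degree evidence for hardness, not a proof of hardness for all polynomial-time algorithms. Given the earlier stages, our matrices $\hat G_j$ have bounded order, but the spectral steps and the final fit are not literally in that class.
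- The lower bound concerns the worst case with a given profile. Further structure, such as sparsity or the intermediate layer of growing width in Tabanelli et al. (2026), can make a particular sequence easier.

## Appendix: Proofs

Relative to a graded subspace $V$, a direction is called *hidden* if it is orthogonal to $V$. The Wick product of a polynomial in $V$ and a polynomial in hidden directions is their ordinary product.

### A.1. Limits of regressions and proof of Proposition 1

Fix a nonprincipal ultrafilter on the indices $p$. Form the Hilbert ultraproduct of the spaces $\mathcal C_w$: its elements are bounded sequences, with the limiting inner product, modulo sequences of limiting norm zero. Call an element *primitive* if it is orthogonal to all Wick products of two elements of lower positive order. For each $w$, choose an orthonormal basis of the primitive elements and give its members grade $w$. Denote all these basis elements by $\bar Z_a=[\bar Z_a^{(p)}]$.

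We use the following result [Jones (2026), Section 3, the ultrapower form of the regularity lemma and the lemmas in its proof; see also Assaad (2026)].

> Along the ultrafilter, the $\bar Z_a^{(p)}$ converge in law to independent standard normal variables. The normalized Hermite products of graded degree $D$ in these variables form an orthonormal basis of the ultraproduct of $\mathcal C_D$, and each Hermite product equals the corresponding Wick monomial. A bounded sequence in $\mathcal C_w$ is primitive if and only if the operator norms of the proper flattenings of its coefficient tensor tend to zero.

By the fourth moment theorem [Nualart and Peccati (2005)], the last condition holds for every sequence converging to a normal law.

We may thus identify the ultraproduct of $\mathcal C_D$ with the graded chaos $\mathcal H_D$ of $\bar Z$. The identification preserves $\diamond$ and therefore $\partial$. The family $\bar Z$ may be uncountable, which does not affect Definition 2.

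The joint laws of $Y^{(p)}$ and finitely many $\bar Z_a^{(p)}$ are tight. Their limits are consistent and define a law for $(Y,\bar Z)$. For bounded continuous $T$ and a finite family $\boldsymbol\psi=[\boldsymbol\psi^{(p)}]$ of chaos elements,

$$[\Pi_DT(Y^{(p)},\boldsymbol\psi^{(p)})]=\Pi_DT(Y,\boldsymbol\psi). \tag{7}$$

Indeed, by $L_2$ approximation of $\boldsymbol\psi$ and uniform integrability, both sides have the same inner product with every Hermite product.

*Proof of Proposition 1.* The variables $E[f(Y)\mid\bar Z]$, for $f$ in a countable dense subset of $C[0,1]$, depend on countably many coordinates. Call these $Z$. By (7), the conditions in Definition 1 hold along the ultrafilter. They reduce to the convergence of countably many real sequences, so they hold along a subsequence.

In the polynomial case, $\boldsymbol\phi^{(p)}$ defines a vector $\boldsymbol\phi$ of graded polynomials of degree at most $k$. Weak continuity gives $Y\mid\bar Z\sim Q(\cdot\mid\boldsymbol\phi)$ and convergence of the expected conditional variances. Take $Z$ to be the coordinates occurring in $\boldsymbol\phi$, and include these convergences when extracting the subsequence. ∎

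We need two further observations.

First, if a profile $(Y,Z)$ is given, its coordinates are orthonormal and primitive, so they can be completed to $\bar Z$. Condition 2 of Definition 1 and (7) imply $E[f(Y)\mid\bar Z]=E[f(Y)\mid Z]$ for every continuous $f$. Hence the added coordinates are independent of $(Y,Z)$.

Second, adding such coordinates does not change $V_\kappa$. When $T$ is a function of $(Y,Z)$, the right side of (5) is unchanged if every direction is projected on the old coordinates. A stable family for the old model therefore remains stable if we enlarge only the spaces with $e\ge w/2$ to contain the new directions. Conversely, a stable family for the enlarged model, intersected with the old directions, is stable for the old model.

### A.2. Stable families and proofs of Proposition 2 and the corollaries

**Lemma 1.** *Let $U$ be $\kappa$-stable, let $T\in L_2(Y,V)$ and $u_i\in U_{w_i}(e_i)$, and put $\beta=\kappa-\sum_ie_i$. If $q_1,\dots,q_l$ are hidden directions of total grade $D$, then*

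$$E[T\cdot(u_1\diamond\cdots\diamond u_m\diamond q_1\diamond\cdots\diamond q_l)]=0$$

*provided that either $l=1$ and $\beta\ge D$, or $l\ge2$ and $\beta>D/2$.*

*Proof.* The case $l=1$ follows from (S2). For $l\ge2$, use (S1) to include $q_3,\dots,q_l$ among the $u_i$, with indices equal to half their grades. This reduces the claim to $l=2$, with grades $w,w'$ and $2\beta>w+w'$.

The expectation is then a Hilbert–Schmidt bilinear form in the two hidden directions. If it is nonzero, it has a pair of singular vectors $x,y$ with a positive singular value. Removing the component in $V$ preserves each $U_w(e)$. So if $x\in U_w(e)$, condition (S2) gives $y\in U_{w'}((w'-\beta+e)^+)$. This index is positive because $y\notin V$. A second application gives

$$x\in U_w\big((e+w+w'-2\beta)^+\big).$$

Start with $e=w/2$ and repeat. After finitely many steps we obtain $x\in V$, a contradiction. ∎

*Proof of Proposition 2.* A $\kappa'$-stable family is $\kappa$-stable when $\kappa\le\kappa'$, which gives monotonicity.

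The family equal to $\mathcal D_w$ for $e\ge\min\{w/2,(w-\kappa)^+\}$, and to $\{0\}$ otherwise, is stable. This gives the bound on grades.

Apply Lemma 1 with $m=0$ and with $T$ equal to $f(Y)$ times a polynomial in $V_\kappa$. It shows that $f(Y)$ is orthogonal to every Hermite product of graded degree at most $\kappa$ containing a hidden factor. The remaining assertions follow. ∎

*Proof of Corollary 1.* Lemma 1 gives $L(V_\kappa)\ge2\kappa$. Conversely, suppose $L(V)\ge2\kappa$. Put $U_w(e)=V\cap\mathcal D_w$ for $e<w/2$, and $U_w(e)=\mathcal D_w$ otherwise.

To check (S2), we may assume $w-\kappa+\sum e_i<w/2$. Take $u$ hidden, split each $u_i$ into its component in $V$ and its hidden component, and absorb the factors in $V$ into $T$. The remaining factors have total grade at most $w+2\sum e_i<2\kappa$, so (5) vanishes. Thus $v\in V$. The family is stable, and $V_\kappa\subseteq V$.

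In the finite case, the increasing spaces $V_\kappa$ are eventually constant. By Proposition 2 they are eventually sufficient, and hence equal to the whole space. This gives $L<\infty$. The final assertion follows from the first part and the bound on grades. ∎

*Proof of Corollary 2.* At $\kappa=11/5$, let $U_1(e)$ contain $Z_1$ exactly when $e\ge2/5$, and let $U_3(e)$ contain $Z_2$ exactly when $e\ge4/5$. Then $V=\{0\}$, and all tests are affine in $Y$.

An output of grade 3 in (S2) has index at least $4/5$. A nonzero output of grade 1 requires at least two factors $Z_2$ or at least four factors $Z_1$ among the $u_i$. Its index is therefore at least $1-11/5+8/5=2/5$. So this family is stable.

For $11/5<\kappa<3$, condition (S2) gives $Z_2\in U_3(3-\kappa)$ and then $Z_1\in U_1((7-3\kappa)^+)$. The last index is below $(\kappa-1)/3$, the positive fixed point of $e\mapsto(1-\kappa+4e)^+$. Iteration gives $Z_1\in V_\kappa$. Proposition 2 excludes $Z_2$ when $\kappa<3$, and (S2) includes it when $\kappa\ge3$. Finally, $E(Y\mid Z_1)=\frac12+b_5(Z_1)$. ∎

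### A.3. Sampling error

**Lemma 2.** *There is $c=c(\kappa,\varepsilon)>0$ such that, conditionally on the earlier stages and uniformly over all regressions,*

$$E\|\hat G_j-G_j\|_{\rm HS}^2\le C_sp^{-c}.$$

*Proof.* Below, $C$ depends only on $s,\kappa,\varepsilon$. We first show by induction that, for an admissible tree,

$$\hat u(\tau)=u(\tau)+\Delta+\Xi,\qquad E\|\Delta\|^2\le Cp^{-1/2},\qquad \operatorname{cov}(\Xi)\preceq Cp^{-\beta(\tau)-\varepsilon/2}I, \tag{8}$$

where $\Delta$ and $\Xi$ are centered.

The subtree estimates $\hat u_i$ are independent. Since $\beta(\tau_i)>1/2$ and $e(\tau_i)>0$, the induction hypothesis gives

$$\operatorname{cov}(\hat u_i)\preceq Cp^{-1/2}I,\qquad E\|\hat u_i\|^2\le Cp^{e(\tau_i)}.$$

Let $B$ be the population multilinear map taking the subtree values to $u(\tau)$. The tensor bound in Section 3.1 gives $\|B\|_{\rm HS}\le C$. Put

$$\Delta=B(\hat u_1,\dots,\hat u_m)-u(\tau),$$

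and expand it in the subtree errors. Each term contains at least one error. Its second moment is bounded by $C$ times the product of the operator norms of the covariances of those errors. Hence $E\|\Delta\|^2\le Cp^{-1/2}$.

The remainder satisfies

$$\langle\Xi,q\rangle=(E_{n_0}-E)[T\cdot(J\hat u_1\diamond\cdots\diamond J\hat u_m\diamond q)].$$

Given the subtrees, it is centered with variance at most $C\|q\|^2\prod_i\|\hat u_i\|^2/n_0$. Taking expectations proves (8).

The map $u\mapsto(q\mapsto\partial_qu)$ is bounded into the Hilbert–Schmidt operators. Thus each $\hat M_i$ has a decomposition $M+\Delta_i+\Xi_i$ as in (8). Put

$$\nu=Cp^{-\beta(\tau)-\varepsilon/2},\qquad d_1=p^j,\qquad d_2=p^{D-j}.$$

By admissibility and (6),

$$\nu d_1\le Cp^{-\varepsilon/2},\qquad \nu^2d_1d_2\le Cp^{-\varepsilon}. \tag{9}$$

Expand the product in step 3 into words in $M+\Delta_i$ and $\Xi_i$. The word with no $\Xi_i$ differs from $(MM^*)^r$ by $O(p^{-1/2})$ in mean square. For matrices $P,Q$ independent of $\Xi_i$, the conditional second moment satisfies

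$$E\|P\Xi_iQ\|_{\rm HS}^2\le\nu\|P\|_{\rm HS}^2\|Q\|_{\rm HS}^2.$$

Use this inequality to cut each remaining word at every $\Xi_i$. A nonempty block of factors $M+\Delta_i$ has bounded second moment. An empty block is an identity matrix and contributes at most $d_1$ or $d_2$, alternately. A maximal run of $l$ noise factors therefore contributes at most:

- $\nu(\nu^2d_1d_2)^{(l-1)/2}$, if it is interior and $l$ is odd;
- $(\nu^2d_1d_2)^{l/2}$, if it is interior and $l$ is even;
- $(\nu^2d_1d_2)^{\lfloor l/2\rfloor}(\nu d_1)^{l\bmod2}$, if it meets exactly one end of the word;
- $d_1(\nu^2d_1d_2)^r\le Cp^{\kappa-r\varepsilon}$, if it is the whole word.

By (9) and the choice of $r$, all of these are $O(p^{-c})$ for some $c>0$. Summing over words and trees proves the lemma. ∎

By Markov's inequality, with probability tending to one, $\|\hat G_j-G_j\|_{\rm HS}\le p^{-c/4}$ at every stage. The class in step 5 has size controlled by $C_{s_p}$. So, also with probability tending to one, the risk of the fit is within $o(1)$ of the smallest risk in that class. Call the intersection of these events the *good event*.

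### A.4. Proof of Theorem 1

Choose any subsequence, any outcomes in the corresponding good events, and a nonprincipal ultrafilter on that subsequence. By Appendix A.1, we may work in the enlarged graded model.

At each fixed stage the list has bounded length, so it defines a list of elements of the spaces $\mathcal H_j$, $j\le\kappa$. Let $S_j$ be the closed span of all elements of degree $j$ obtained at finite stages. Let $\mathcal F$ be the $\sigma$-field generated by all these elements.

By (7), the population trees and operators at each fixed stage pass to the limit. The good event gives two facts:

- **(a)** each vector appended at stage $s$ lies in the range of the corresponding $G_j$;
- **(b)** $\langle q,G_jq\rangle\le1/s$ for every unit $q\in\mathcal H_j$ orthogonal to $S_j$.

**Step 1: Closure.** The positive operators $sN_s$ increase with $s$. Their resolvents $J_s$ converge strongly to the projection $J$ onto $\bigcap_l\ker\partial_{\psi_l}$. To see this, note that $J_s$ fixes that space. Its orthogonal complement is the closed span of vectors $x=N_{s_0}^{1/2}y$, and for $s\ge s_0$,

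$$\|J_sx\|^2\le\langle x,J_sx\rangle\le\langle x,(I+sN_{s_0})^{-1}x\rangle\le\|y\|^2/s.$$

Call an admissible tree *ideal* if it uses this $J$ and arbitrary tests in $L_2(Y,\mathcal F)$. We claim that, for an ideal tree and $j$ as in (6),

$$\partial_qu(\tau)\in S_j\quad\text{for all }q\in\mathcal H_{D-j}. \tag{10}$$

A fixed tree whose tests are trigonometric with rational frequencies occurs at all late stages. For a unit vector $q'\perp S_j$, fact (b) and Jensen's inequality give $\|M_{\tau,j}^*q'\|^{2r}\le1/s$ at those stages. Letting $s\to\infty$ proves (10) for such trees. These tests have dense span in $L_2(Y,\mathcal F)$, and $u(\tau)$ is continuous and multilinear in its tests. This proves the claim.

**Step 2: The list is generated by directions.** Put $V=\bigoplus_j(S_j\cap\mathcal D_j)$, and choose coordinates adapted to $V$. We show by induction on $w\le\kappa$ that every $\psi\in S_w$ is $\sigma(V)$-measurable.

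Apply (10) to the one-node tree with test $\psi$. For every coordinate $Z_b$ of grade below $w$, it gives

$$\partial\psi/\partial Z_b=\partial_{Z_b}\psi\in S_{w-w_b}.$$

By induction, these derivatives involve only $V$. Hence every Hermite monomial of $\psi$ with at least two factors involves only $V$. So $\psi$ is a polynomial in $V$ plus a direction $z$.

The direction $z$ is $\mathcal F$-measurable. Applying (10) with test $z$ and $j=D=w$ gives $z\in S_w$, and hence $z\in V$. This completes the induction.

It follows that $\mathcal F=\sigma(V)$ up to null sets, and that $J$ projects onto the polynomials in hidden directions. Moreover, for every ideal tree,

$$Ju(\tau)\text{ is a hidden direction, and it is zero if }e(\tau)\le0. \tag{11}$$

Indeed, a hidden monomial of degree $D$ with at least two factors has a factor of grade $j\le D/2<\beta(\tau)$. That factor is orthogonal to $S_j$, so the monomial has coefficient zero by (10). If $e(\tau)\le0$, then (10) with $j=D$ gives $u(\tau)\in S_D$, whence $Ju(\tau)=0$.

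**Step 3: Exhaustiveness.** For $e<w/2$, let $U_w(e)$ be the closed span of $V\cap\mathcal D_w$ and all $Ju(\tau)$, where $\tau$ is ideal of degree $w$ with $e(\tau)\le e$. For $e\ge w/2$, put $U_w(e)=\mathcal D_w$. By (11), $\bigoplus_wU_w(0)=V$.

To verify (S2), we may assume

$$e:=w-\kappa+\sum_ie_i<w/2.$$

By linearity and continuity, it is enough to consider $u_i$ of three types:

1. a direction in $V$;
2. a nonzero $Ju(\tau_i)$, with $0<e(\tau_i)\le e_i$;
3. an arbitrary hidden direction, with $e_i\ge w_i/2$.

Only hidden $u$ need be considered in (5). Absorb the Wick product of the factors of type 1 into $T$. Form a tree $\tau$ with this test, the subtrees of type 2, and degree $D=w+\sum_{\text{type 3}}w_i$. Then

$$\beta(\tau)\ge w-e+\sum_{\text{type 3}}w_i/2>D/2,$$

so $\tau$ is ideal.

The right side of (5) is the inner product of $Ju(\tau)$ with the Wick product of $u$ and the factors of type 3. If there is a factor of type 3, this vanishes by (11), and $v\in V$. Otherwise $v-Ju(\tau)\in V$ and $e(\tau)\le e$. In both cases $v\in U_w(e^+)$.

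The family is therefore stable, and $V_\kappa\subseteq V$.

**Step 4: Unbiasedness.** In this step $U$ is the smallest stable family, and "hidden" refers to $V_\kappa$. Suppose that the predictors from all stages before $s$ are $\sigma(V_\kappa)$-measurable.

Let $\mathcal L_D(\beta)$ be the closed subspace of $\mathcal H_D$ spanned by elements of the forms

$$g\qquad\text{and}\qquad g\diamond z,$$

where $g$ is $\sigma(V_\kappa)$-measurable and $z$ is a hidden direction in $U_{w'}((w'-\beta)^+)$ for some $w'\le D$. The self-adjoint operator $N_s$ acts only on the factor $g$. Hence $N_s$ and $J_s$ preserve this subspace.

We show by induction on the tree that $u(\tau)\in\mathcal L_D(\beta(\tau))$ at stage $s$. By the induction hypothesis, each $J_su(\tau_i)$ is a limit of linear combinations of elements $g_i$ and $g_i\diamond z_i$, with $z_i$ in the space of index $e(\tau_i)$.

Pair $u(\tau)$ with $g\diamond q_1\diamond\cdots\diamond q_l$, where the $q$'s are hidden directions, and absorb the Wick product of all the $g$'s into the test. If $l\ge2$, the result is zero by Lemma 1, because $\beta(\tau)>D/2$. If $l=1$ and $q_1$ has grade $w'$, the result is zero by (S2) whenever $q_1\perp U_{w'}((w'-\beta(\tau))^+)$. This proves the assertion about $u(\tau)$.

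Every nonzero hidden factor occurring in $\mathcal L_D(\beta)$ has grade greater than $\beta$. When $j\le\beta(\tau)$, the element $\partial_qu(\tau)\in\mathcal H_j$ therefore contains no hidden factor. By (a), the predictors appended at stage $s$ are $\sigma(V_\kappa)$-measurable.

Induction on $s$, together with Step 3, gives

$$V=V_\kappa,\qquad \mathcal F=\sigma(V_\kappa).$$

**Step 5: Return to finite $p$.** In the limit, each retained predictor is approximable by polynomials of degree at most $\kappa$ in finitely many coordinates of $V_\kappa$. Each direction in $V_\kappa$ is approximable by finite linear combinations of retained predictors. Also, $E[f(Y)\mid V_\kappa]$ is approximable by finite combinations of the tests with $\theta_0=0$. Every such fixed combination is available in step 5 of the procedure for all $p$ in some set of the ultrafilter.

Suppose that part 1 or 2 of the theorem failed, or that the conditional risk exceeded $R_f(\kappa)$ by a fixed amount with probability not tending to zero. We could then choose a subsequence, and outcomes in its good events, exhibiting that failure by a fixed margin. This contradicts the preceding approximations. Since $\hat F$ is bounded, the bound on the conditional risk gives part 3. ∎

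### A.5. Proof of Theorem 2

We begin with a version of the cumulant bound of Schramm and Wein (2022) for conditionally independent observations.

**Lemma 3.** *Let $\ell$ be a random density with respect to a probability measure $\mu$, with $1/h\le\ell\le h$, and let $\theta$ be a bounded random variable. Given $(\ell,\theta)$, let $\xi_1,\dots,\xi_n$ be independent with density $\ell$. Define the joint cumulant*

$$K_t(z_1,\dots,z_t)=\operatorname{cum}(\theta,\ell(z_1),\dots,\ell(z_t)).$$

*If $F(\xi_1,\dots,\xi_n)$ has order at most $t_0$, then*

$$(E\theta F)^2\le EF^2\sum_{t=0}^{t_0}(nh)^t\|K_t\|_{L_2(\mu^t)}^2.$$

*Proof.* In the moment–cumulant formula, group the partitions by the block containing $\theta$. This gives

$$E\Big[\theta\prod_{i=1}^n\ell(z_i)\Big]=\sum_{S\subseteq\{1,\dots,n\}}K_{|S|}(z_S)\,E\prod_{i\notin S}\ell(z_i).$$

Consequently,

$$E\theta F=\sum_SE\int K_{|S|}(z_S)\,E(F\mid\xi_S=z_S,\ell)\,d\mu^S.$$

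Since $\int\ell\,d\mu=1$, each $K_t$ integrates to zero in every argument. We may therefore replace the conditional expectation by the Hoeffding component $F_S^\ell$ of $F$ under the density $\ell$; the two differ by functions of fewer variables. These components vanish for $|S|>t_0$, and

$$\sum_Sh^{-|S|}\|F_S^\ell\|^2_{L_2(\mu^S)}\le E(F^2\mid\ell).$$

The Cauchy–Schwarz inequality completes the proof. ∎

**Step 1: The prior.** For each coordinate $a$, let $A_a\in(\mathbb R^p)^{\otimes w_a}$ have independent standard normal entries, independently over $a$. Put

$$Z_a^A(\mathbf x)=\big\langle A_a,(\mathbf x/\|\mathbf x\|)^{\otimes w_a}\big\rangle.$$

For every fixed $\mathbf x\ne\mathbf 0$, these are independent standard normal variables under the prior. The covariance of $Z_a^A(\mathbf x)$ and $Z_a^A(\mathbf x')$ is $\rho^{w_a}$, where $\rho$ is the cosine of the angle between $\mathbf x$ and $\mathbf x'$.

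Draw $Y^\circ$ from the conditional law of $Y$ given $Z=Z^A(\mathbf X)$. Let $h=\lceil\log p\rceil$, and round $Y^\circ$ to the grid $\{1/h,\dots,1\}$. With probability $1/h$, replace the result by a uniform grid point. This defines $Y^{(p)}$.

Let $\mu$ be the product of $N(\mathbf 0,\mathbf I_p)$ and the uniform law on the grid. With respect to $\mu$, the observations have density

$$\ell_A(\mathbf x,y)=g_y(Z^A(\mathbf x))\in[1/h,h],\qquad g_y(Z)=E[T_y(Y)\mid Z],$$

where $T_y(Y)=1/h+(h-1)I(Y\text{ rounds to }y)$.

A graded polynomial of degree at most $k$ in $Z^A(\mathbf x)$ is a polynomial of degree at most $k$ in $\mathbf x/\|\mathbf x\|$. This holds also for $L_2$ limits, because such polynomials form a finite-dimensional space. It is therefore a function of $\|\mathbf x\|^2$ and at most $k$ homogeneous polynomials in $\mathbf x$. This proves the last assertion of the theorem.

**Step 2: The profile.** For $g\in L_2(Z)$, the average $E_{\mathbf X}g(Z^A(\mathbf X))$ has prior mean $Eg$. By Mehler's formula, its prior variance is at most $\|g\|^2E|\rho|\to0$, where $\rho$ is the cosine between two independent predictors.

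Rounding and replacement have vanishing effect on continuous functions of the response. Thus, in prior probability, $(Y^{(p)},Z^A(\mathbf X))$ converges in law to $(Y,Z)$, and

$$\|E[f(Y^{(p)})\mid\mathbf X]\|\to\|E[f(Y)\mid Z]\|. \tag{12}$$

Let $\mathbf H_w$ be the Hermite tensor of order $w$. Its terms other than $\mathbf X^{\otimes w}$ have root mean square norm $O(p^{(w-1)/2})$. Hence

$$E\big\|(\mathbf X/\|\mathbf X\|)^{\otimes w}-p^{-w/2}\mathbf H_w(\mathbf X)\big\|^2\to0.$$

So $Z_a^A$ is asymptotically equivalent in $L_2$ to a unit vector of $\mathcal C_{w_a}$, in prior probability.

Only countably many convergences are involved. We can choose sets $\mathcal P_p$, of prior probability tending to one, on which they all hold uniformly. Along any sequence from these sets, condition 1 of Definition 1 holds. By (7), it implies

$$\liminf_p\|\Pi_Df(Y^{(p)})\|\ge\|\Pi_Df(Y)\|$$

for each $D$. By (12), the sums over $D$ of the squared norms converge, so convergence holds for each $D$. This proves part 1.

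**Step 3: Reduction to cumulants.** Write $V=V_\kappa$. Condition on $\mathbf X_0$ and on the tensors $A_a$ with $Z_a\in V$. Let

$$g_*=E[f(Y)\mid Z]-E[f(Y)\mid V],\qquad \theta=g_*(Z^A(\mathbf X_0)).$$

Subtract from $\hat F$ the value of $E[f(Y)\mid V]$ at $Z^A(\mathbf X_0)$, and call the difference $F$. Conditionally, $F$ has order at most $p^\delta$. Lemma 3, followed by Cauchy–Schwarz over the conditioning variables, gives

$$E[f(Y_0^\circ)-\hat F]^2=R_f(\kappa)-2E\theta F+EF^2\ge R_f(\kappa)-\Theta,$$

where

$$\Theta=\sum_{1\le t\le p^\delta}(nh)^tEK_t^2.$$

The last expectation is over the conditioning variables and independent points $(\mathbf x_i,y_i)\sim\mu$. The term $t=0$ is absent because $\theta$ is conditionally centered. Since $\|f(Y_0)-f(Y_0^\circ)\|\to0$, it remains to prove $\Theta\to0$.

**Step 4: Diagram expansion.** Put $\mathbf x_0=\mathbf X_0$. Let $\rho_{ij}$ be the cosine between $\mathbf x_i$ and $\mathbf x_j$, and let $\rho=\max_{i\ne j}|\rho_{ij}|$.

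With the $V$-coordinates fixed, $K_t$ is the cumulant of functions $g^{(0)},\dots,g^{(t)}$ of correlated copies of the hidden coordinates. Here $g^{(0)}$ is a section of $g_*$, and $g^{(i)}$ is a section of $g_{y_i}$. For large $p$, all are bounded by $h$.

The order-$d$ Hermite tensor of a function $g$ is the multilinear form

$$(q_1,\dots,q_d)\mapsto E[g\cdot(q_1\diamond\cdots\diamond q_d)].$$

Its Hilbert–Schmidt norm is at most $\sqrt{d!}\,\|g\|$.

The Gaussian diagram formula expresses $K_t$ as a sum over connected multigraphs without loops on $\{0,\dots,t\}$. Let $m_{ij}$ be the edge multiplicities and $d_i$ the vertex degrees. Place at vertex $i$ the order-$d_i$ Hermite tensor of $g^{(i)}$. Assign a grade $w$ to each edge, contract that edge over the hidden directions of grade $w$, and multiply by $\rho_{ij}^w$. Finally, divide by $\prod_{i<j}m_{ij}!$ and sum over the assignments.

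A contraction without loops is bounded by the product of the Hilbert–Schmidt norms. For a graph with $m$ edges,

$$\frac{\prod_i\sqrt{d_i!}}{\prod_{i<j}m_{ij}!}=\prod_i\Big(\frac{d_i!}{\prod_{j\ne i}m_{ij}!}\Big)^{1/2}\le t^m.$$

There are at most $t^{2m}$ such graphs, and $\binom{W-1}{m-1}$ assignments of total grade $W$. The terms of total grade $W$ therefore contribute at most

$$(2t^3\rho)^W\prod_{i=0}^t\|g^{(i)}\|. \tag{13}$$

The diagram formula is an identity for polynomials. To extend it to our functions when $2t^3\rho\le1/2$, note that the series is continuous in the $L_2$ norms of the $g^{(i)}$, by (13).

The cumulant is also continuous in these norms. Indeed, $t^2\rho\le1$, so multiplying all cross-covariances by $t$ leaves a positive semidefinite covariance. Each Gaussian copy can thus be written as $t^{-1/2}$ times a member of another correlated standard Gaussian family, plus independent noise. Hölder's inequality and hypercontractivity from $L_2$ to $L_{t+1}$ then bound every joint moment of distinct $g^{(i)}$ by the product of their $L_2$ norms.

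**Step 5: Every nonzero diagram has $W\ge\kappa t$.** Let $\mathcal L$ be the closure of

$$\{E(T\mid\text{hidden coordinates}):T\in L_2(Y,V)\}.$$

Almost surely, $g^{(i)}\in\mathcal L$ for $i\ge1$. To see this, take $q\perp\mathcal L$. Then $E[T_y(Y)b(V)q]=0$ for every bounded $b$, so almost every section of $g_y$ is orthogonal to $q$. Apply this to a countable basis of $\mathcal L^\perp$.

By continuity, for hidden directions, (S2) and Lemma 1 hold with any element of $\mathcal L$ in place of $T$. In (S2), the output is now projected on the hidden directions.

Consider a nonzero diagram. As long as some vertex other than 0 has exactly one remaining edge, remove that vertex. It sends along the edge the hidden direction obtained by contracting its tensor with the directions it has already received. If the edge has grade $w$, assign this direction the number

$$e=w-\kappa+\sum(\text{numbers received}).$$

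By induction and (S2), the direction lies in $U_w(e^+)$, where $U$ is the smallest stable family. It is nonzero and hidden, so $e>0$. Also, $e$ equals the total grade of the removed branch, including its outgoing edge, minus $\kappa$ times its number of vertices.

When removal stops, let $c_i$ be the sum of the numbers received by a remaining vertex $i$, and let $D_i$ be the total grade of its remaining edges. Every remaining vertex $i\ne0$ has at least two edges, and its contracted tensor is nonzero. Lemma 1 gives $\kappa-c_i\le D_i/2$. Hence

$$W-\kappa t=c_0+\frac{D_0}{2}+\sum_{i\ne0\text{ remaining}}\Big(c_i+\frac{D_i}{2}-\kappa\Big)\ge0.$$

**Step 6: Summation.** Choose $\delta<\min\{1/8,\varepsilon/(8\kappa)\}$, and let $1\le t\le p^\delta$. On the event $\rho\le p^{-1/2+\delta}$, Step 5 and (13) give, for large $p$,

$$K_t^2\le4h^{2t+2}\big(4p^{-1+8\delta}\big)^{\kappa t}.$$

The complementary event has probability at most $2t^2\exp(-p^{2\delta}/2)$, by the spherical cap bound. On that event, the partition formula for cumulants gives $|K_t|\le[(t+1)^2h]^{t+1}$.

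Since $n\le p^{\kappa-\varepsilon}$,

$$\Theta\le4h^2\sum_{t\ge1}\big(4^\kappa h^3p^{-\varepsilon+8\delta\kappa}\big)^t+\exp\{O(p^\delta\log p)-p^{2\delta}/2\}\to0.$$

This proves part 2. ∎
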